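\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\title[Fractional wave operators]{The Lorentzian Calder\'on problem for wave operators and their fractional powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a wave operator whose smooth coefficients depend on space and time, and which is the d'Alembertian outside a bounded set. We show that a fractional power of it, with sources in an arbitrarily small open set in the past and observations in another in the far future, determines the Lorentzian metric and the lower order terms up to the natural gauge. One exponent must be excluded in even space dimensions. The only geometric assumption is global hyperbolicity. The moment argument of Ghosh and Uhlmann turns the nonlocal data into data for a local wave equation in one more dimension, and we solve the resulting local problem. This also solves the Lorentzian Calder\'on problem for all globally hyperbolic metrics that are Minkowskian outside a compact set.
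\end{abstract}
\maketitle

\section{Introduction and Statement of the Results}

The Lorentzian Calder\'on problem asks whether a medium that changes in time can be identified from the waves that enter and leave it. We study this problem and its nonlocal counterpart.

Let $B=\{|x|<R\}\subset\R^n$, and let $g$ be a metric of signature $(-,+,\dots,+)$ on $\R^{1+n}$, with wave operator $\Box_g=-\operatorname{div}_g\nabla_g$. One considers
\[
\Box_gv=0\quad\mbox{in }\R\times B,\qquad v=0\quad\mbox{for }t\ll0,
\]
and asks whether the Cauchy data of the solutions on $\R\times\partial B$ determine $g$, up to a change of variables.

For coefficients independent of time this is settled by the boundary control method \cite{BK}, which extends to coefficients analytic in time \cite{Es}. That method rests on unique continuation across timelike surfaces, which fails for general smooth coefficients \cite{Al}. In the smooth case, a potential can be recovered on a known background that satisfies curvature bounds or is close to the Minkowski space \cite{AFO1,AFO2}. For an unknown metric that is Minkowskian outside a compact set, Oksanen, Rakesh and Salo \cite{ORS} proved uniqueness when one of the two metrics being compared is the Minkowski metric. To our knowledge, the case of two arbitrary metrics has remained open.

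The nonlocal theory began with the elliptic problem of \cite{GSU}. Ghosh and Uhlmann \cite{GU} showed that exterior data for a fractional power of an elliptic operator determine the Cauchy data of the operator itself. Their idea is to apply the known exterior operator repeatedly to the nonlocal data, which produces all moments of a family of local solutions. Here we carry this idea over to hyperbolic operators.

Put $\Omega=(-R,R)\times B$ and $\Box=\partial_t^2-\Delta$. We call
\begin{equation}\label{P}
P=\Box_g+X+q\quad\mbox{on }\R^{1+n}
\end{equation}
\emph{admissible} if $g$ is smooth and globally hyperbolic, $X$ is a smooth complex vector field, $q$ is a smooth complex function, and the coefficients of $P-\Box$ have compact support in $\Omega$. The time orientation is that of $\partial_t$ outside $\Omega$.

\medskip
\paragraph{\bf Nonlocal equation}
For $f\in C_c^\infty(\R^{1+n})$ and $z\in\mathbb C$, let $E(z)f$ be the solution of $(P+z)u=f$ that vanishes for $t\ll0$. For $0<a<1$, the causal solution of $P^au=f$ is defined by Balakrishnan's formula
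\begin{equation}\label{frac}
u=P^{-a}f=\frac{\sin\pi a}{\pi}\int_0^\infty z^{-a}E(z)f\,dz .
\end{equation}
For $P=\Box$ this is the hyperbolic potential of M.~Riesz \cite{Ri}. Fractional powers of $\Box$ also arise as Dirichlet-to-Neumann maps in anti-de Sitter space \cite{EGV}.

\medskip
\paragraph{\bf Nonlocal data}
For non-empty open sets $W,\widetilde W$ outside $\overline\Omega$ we put
\[
\mathcal C_{(W,\widetilde W)}=\big\{(f,\,P^{-a}f|_{\widetilde W}):f\in C_c^\infty(W)\big\}.
\]

\paragraph{\bf (A) Nonlocal inverse problem}
Is $P$ determined by $\mathcal C_{(W,\widetilde W)}$, up to gauge?

\medskip
\paragraph{\bf (B) Local inverse problem}
Is $P$ determined, up to gauge, by the set
\[
\mathcal C_{\R\times\partial B}=\big\{(v,\partial_\nu v)|_{\R\times\partial B}:v\in C^\infty(\R\times\overline B),\ Pv=0,\ v=0\mbox{ for }t\ll0\big\}?
\]

\medskip
We answer both questions. In (A) the sources lie in the past of $\Omega$ and the observations in its future. Given admissible $P_1,P_2$, we take $W$ bounded and
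\begin{equation}\label{pos}
W\subset\{t<-2R-|x|\},\qquad \widetilde W\subset\{t>2R+T+|x|\}.
\end{equation}
Here $T$ is any number larger than the maximal length of a $g_l$-causal curve from $\overline W$ to $\overline\Omega$, $l=1,2$. These lengths are finite by global hyperbolicity.

\begin{Theorem}\label{thm1}
Let $n\geq1$ and $0<a<1$, with $a\neq\frac12$ if $n$ is even. Let $P_1,P_2$ be admissible, and let $W,\widetilde W$ be non-empty open sets as in \eqref{pos}. Suppose that $\mathcal C^{(1)}_{(W,\widetilde W)}=\mathcal C^{(2)}_{(W,\widetilde W)}$. Then there are a diffeomorphism $\Phi$ of $\R^{1+n}$ and a smooth nowhere vanishing function $\mu$, with $\Phi=\mathrm{Id}$ and $\mu=1$ outside $\Omega$, such that
\begin{equation}\label{gauge}
g_1=\Phi^*g_2,\qquad P_1(\mu\,\Phi^*v)=\mu\,\Phi^*(P_2v)\quad\mbox{for all }v\in C^\infty(\R^{1+n}).
\end{equation}
\end{Theorem}

There is no assumption on analyticity, curvature or conjugate points, and both sets may be arbitrarily small. The latter is a nonlocal effect: for $a=1$ and $n=3$ these data say nothing about $P$. In Section \ref{sec4} we show this, and also that neither the gauge nor the restriction on $a$ can be removed.

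The local part of the proof answers (B) as well.

\begin{Theorem}\label{thm2}
Let $n\geq2$, and let $P_1,P_2$ be admissible with $\mathcal C^{(1)}_{\R\times\partial B}=\mathcal C^{(2)}_{\R\times\partial B}$. Then there are a diffeomorphism $\Phi$ of $\R^{1+n}$, a smooth nowhere vanishing $\mu$ and a smooth $\lambda>0$, with $\Phi=\mathrm{Id}$ and $\mu=\lambda=1$ outside $\Omega$, such that
\[
P_1(\mu\,\Phi^*v)=\lambda\mu\,\Phi^*(P_2v)\quad\mbox{for all }v\in C^\infty(\R^{1+n}).
\]
If $P_l=\Box_{g_l}$ for $l=1,2$, then $g_1=\Phi^*g_2$.
\end{Theorem}

Both proofs use that the unknown region is bounded in time. We make no claim about coefficients that are unknown for all times.

\subsection{Corollaries of Theorem \ref{thm1}}
In the following two cases the diffeomorphism disappears.

\subsection*{Isotropic case}
Let $P_l=\partial_t^2-c_l(t,x)^2\Delta$, where $c_l>0$ and $c_l-1\in C_c^\infty(\Omega)$. These operators are admissible, with $g_l=-dt^2+c_l^{-2}dx^2$. The lines $t\mapsto(t,x)$ are geodesics of both metrics. An isometry that fixes them for $t\ll0$ fixes them for all $t$, so $\Phi=\mathrm{Id}$.

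\begin{Theorem}
Under the hypotheses of Theorem \ref{thm1}, the wave speeds satisfy $c_1=c_2$.
\end{Theorem}

\subsection*{Recovering the lower order terms}
An isometry of a connected spacetime that is the identity on an open set is the identity. Comparing coefficients in \eqref{gauge} then gives the following.

\begin{Theorem}
If $g_1=g_2=g$ in Theorem \ref{thm1}, then $X_2=X_1-2\mu^{-1}\nabla_g\mu$ and $q_2=\mu^{-1}P_1\mu$. In particular, $X_1=X_2$ implies $q_1=q_2$.
\end{Theorem}

The Riemannian counterpart of Theorem \ref{thm1} was proved in \cite{FGKRSU}, following the results on closed manifolds in \cite{Fe,FGKU}. A potential is included in \cite{FKU}, and a solution of the smooth local elliptic problem has been announced in \cite{OA}. The proofs in \cite{FGKU,FGKRSU} end with the boundary control method, which is not available here.

Our replacement for it draws on several earlier ideas. Coefficients are read off from the trace of a wave on its front, and this trace is estimated through the equation, as in Rakesh and Salo \cite{RS}, who adapted the method of Bukhgeim and Klibanov. Krishnan, Rakesh and Senapati \cite{KRS} did this with a family of delayed fronts, for time-dependent lower order terms on the Minkowski space. Phases of distorted plane waves are used to construct the diffeomorphism in \cite{ORS}. The identification of points by their earliest light signals comes from the work of Kurylev, Lassas and Uhlmann \cite{KLU}. The step that we add is Lemma \ref{lemC}. It recovers the metric across a small piece of any spacelike surface, without loss of derivatives. It uses only first arrivals, so caustics do not interfere.

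Section \ref{sec2} collects facts on causality and justifies \eqref{frac}. Section \ref{sec3} reduces (A) to a local problem and proves Theorems \ref{thm1} and \ref{thm2}. Section \ref{sec4} treats the gauge and the exceptional exponent.

\section{Functional framework}\label{sec2}

\subsection{Causality and Green operators}
Let $(N,h)$ be globally hyperbolic. We write $y\ll p$ if a future timelike curve runs from $y$ to $p$, and $y\leq p$ if a future causal curve does or $y=p$. We use the following facts, see \cite[Chapters 10 and 14]{ON} and \cite{BS}.
\begin{itemize}
\item[(F1)] The relation $\leq$ is a closed partial order and $\ll$ is open. The boundary of $\{y:y\leq p\}$ is $\{y:y\leq p,\ y\not\ll p\}$. The points causally between two compact sets form a compact set. A future or past inextendible causal curve eventually leaves every compact set for good.
\item[(F2)] If $y\not\ll p$, every causal curve from $y$ to $p$ is, up to parametrization, an unbroken null geodesic, and no interior point of it is conjugate to an endpoint.
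\item[(F3)] The time separation $\tau(y,p)$ is finite and continuous, and for $y\leq p$ it is attained by a causal curve. There is a smooth \emph{temporal function}, that is, a function that increases to the future and has timelike differential.
\end{itemize}

A \emph{wave operator} for $h$ is an operator $Q=\Box_h+X+q$ with smooth $X,q$. It has a retarded Green operator $G$, continuous as a map $C_c^\infty\to C^\infty$ and $\mathcal E'\to\mathcal D'$, and $QG=GQ=\mathrm{Id}$ on $\mathcal E'$. A solution that vanishes in the past of a Cauchy surface is supported in the causal future of its source. See \cite[Chapter 3]{BGP}. By \cite[Theorem 6.5.3]{DH}, we also have:
\begin{itemize}
\item[(F4)] The kernel of $G$ is supported in $\{(p,y):y\leq p\}$. It is singular on the diagonal and at all pairs joined by a future null geodesic from $y$ to $p$.
\end{itemize}

\subsection{The fractional operator}
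Let $P$ be admissible. By (F1), both ends of an inextendible causal curve lie outside $\overline\Omega$. Such a curve therefore crosses each plane $\{t=c\}$ with $|c|\geq R$, and it can only cross upwards. So these planes are Cauchy surfaces, and $E(z)$ is the retarded Green operator of $P+z$.

We add a space variable $\sigma$ and put
\begin{equation}\label{Q}
Q=P-\partial_\sigma^2,\qquad h=g+d\sigma^2\qquad\mbox{on }\R^{1+n}\times\R .
\end{equation}
The metric $h$ is globally hyperbolic, with Cauchy surfaces $\{t=c\}$, $|c|\geq R$. If $\tau$ is the time separation of $g$, then by (F3)
\begin{equation}\label{prod}
(y,\sigma')\leq(p,\sigma)\iff y\leq p\ \mbox{ and }\ |\sigma-\sigma'|\leq\tau(y,p).
\end{equation}

\begin{Lemma}\label{lemPW}
Let $K_0,K_1\subset\R^{1+n}$ be compact and $T>T_0=\max_{K_0\times K_1}\tau$. For every $k$ there are $k'$ and $C$ with the following property. For smooth $f$ supported in $K_0$, the function $\kappa\mapsto E(-\kappa^2)f\in C^k(K_1)$ is entire, and
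\[
\|E(-\kappa^2)f\|_{C^k(K_1)}\leq C(1+|\kappa|)^{k'}e^{T|\re\kappa|}\|f\|_{C^{k'}} .
\]
\end{Lemma}

\begin{proof}
The function $e^{\kappa\sigma}E(-\kappa^2)f$ solves $Qw=e^{\kappa\sigma}f$ and vanishes for $t\ll0$. Let $\chi\in C_c^\infty(-T,T)$ equal one near $[-T_0,T_0]$. By \eqref{prod}, $w=G(\chi(\sigma)e^{\kappa\sigma}f)$ near $K_1\times\{0\}$. Both claims follow from the continuity of $G$.
\end{proof}

Iterating $E(z)Pf=f-zE(z)f$ gives, for every $M\geq1$,
\begin{equation}\label{res}
E(z)f=\sum_{i<M}z^{-i-1}(-P)^if+z^{-M}E(z)(-P)^Mf .
\end{equation}
By Lemma \ref{lemPW}, $E(z)f=O(1/z)$ in $C^\infty$ as $z\to+\infty$. Hence \eqref{frac} converges in $C^\infty(\R^{1+n})$.

\section{Inverse problems}\label{sec3}

\subsection{Nonlocal inverse problem}
Let $f\in C_c^\infty(W)$ and $D(z)=E_1(z)f-E_2(z)f$. The hypothesis of Theorem \ref{thm1} reads
\begin{equation}\label{hyp}
\int_0^\infty z^{-a}D(z)\,dz=0\quad\mbox{in }\widetilde W .
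\end{equation}

\begin{Proposition}\label{propM}
Under the hypotheses of Theorem \ref{thm1}, $D(m^2)=0$ outside $\Omega$ for every $m>0$.
\end{Proposition}

\begin{proof}
The moment argument of \cite[Proposition 3.1]{GU} needs exponential decay, which $D(m^2)$ need not have. We obtain such decay by passing to imaginary masses.

We have $(\Box+z)D(z)=F(z)$, where
\[
F(z)=(\Box-P_1)E_1(z)f-(\Box-P_2)E_2(z)f\in C_c^\infty(\Omega).
\]
The sum in \eqref{res} vanishes on $\Omega$. So Lemma \ref{lemPW} shows that $F(-\kappa^2)$ is entire in $\kappa$, and that for every $M$
\begin{equation}\label{Fb}
\|F(-\kappa^2)\|_{L^\infty}\leq C_M(1+|\kappa|)^{-M}e^{T|\re\kappa|}.
\end{equation}

Put $\nu=(n-1)/2$ and $\ell(t,x)=(t^2-|x|^2)^{1/2}$. In the open forward cone, the retarded fundamental solution of $\Box+m^2$ equals $\frac12(2\pi)^{-\nu}(m/\ell)^\nu J_{-\nu}(m\ell)$. For $\re\kappa\geq0$, $\kappa\neq0$, let $\mathcal K(\kappa,\ell)=(\kappa/\ell)^\nu K_\nu(\kappa\ell)$. The connection formula for Bessel functions gives
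\[
\pi i\,(m/\ell)^\nu J_{-\nu}(m\ell)=e^{i\pi\nu}\mathcal K(-im,\ell)-e^{-i\pi\nu}\mathcal K(im,\ell).
\]
If $p$ lies in the cone $\mathcal F=\{t>2R+|x|\}$ and $p'\in\overline\Omega$, then $p-p'$ lies in the open forward cone. So for $p\in\mathcal F$ we may set
\[
V(\kappa,p)=\int_\Omega\mathcal K\big(\kappa,\ell(p-p')\big)F(-\kappa^2,p')\,dp',
\]
and with $c_n=(2\pi i)^{-1}(2\pi)^{-\nu}$ we have
\begin{equation}\label{DV}
D(m^2,p)=c_n\big(e^{i\pi\nu}V(-im,p)-e^{-i\pi\nu}V(im,p)\big).
\end{equation}
The function $V$ is holomorphic in $\kappa$ for $\re\kappa>0$, continuous up to the imaginary axis except at $0$, and real analytic in $p$. Bessel's equation gives $\Box V=\kappa^2V$.

By \eqref{pos}, $\ell(p-p')\geq T+\delta$ for some $\delta>0$ when $p$ lies in a compact subset of $\widetilde W$. By \eqref{Fb}, $V$ and its derivatives in $p$ are then $O(|\kappa|^{-M}e^{-\delta\re\kappa})$ for every $M$ as $\kappa\to\infty$. They grow at most logarithmically as $\kappa\to0$. By Cauchy's theorem,
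\[
\int_0^\infty m^{1-2a}V(\mp im,p)\,dm=e^{\pm i\pi(1-a)}\int_0^\infty\kappa^{1-2a}V(\kappa,p)\,d\kappa .
\]
Together with \eqref{DV} this yields
\begin{equation}\label{rot}
\int_0^\infty z^{-a}D(z)\,dz=4ic_n\sin\big(\pi(a-\nu)\big)\int_0^\infty\kappa^{1-2a}V(\kappa,\cdot)\,d\kappa\quad\mbox{in }\widetilde W .
\end{equation}

The sine is not zero by our assumption on $a$. So the last integral vanishes in $\widetilde W$, by \eqref{hyp}. Applying $\Box^j$ to it, we get
\[
\int_0^\infty\kappa^{2j}\,\kappa^{1-2a}V(\kappa,p)\,d\kappa=0,\qquad p\in\widetilde W,\quad j=0,1,2,\dots
\]
The cosine transform of $\kappa^{1-2a}V(\kappa,p)$ is holomorphic in a strip about the real axis, and all its derivatives at $0$ vanish. Hence $V(\kappa,p)=0$ for $\kappa>0$ and $p\in\widetilde W$. Analytic continuation in $\kappa$ and $p$, together with \eqref{DV}, gives $D(m^2)=0$ in $\mathcal F$.

We finish with a classical argument, cf.\ \cite{Go}. For $t\geq R$, $D(m^2)$ is a free Klein--Gordon wave, and all of its conserved energy lies in $\{|x|\geq t-2R\}$. But for every free wave of finite energy, the energy in this region tends to zero as $t\to\infty$. Indeed, if the Fourier transforms of the data are in $C_c^\infty$, the group speeds $|\xi|(|\xi|^2+m^2)^{-1/2}$ are bounded by a constant less than one, and we can integrate by parts. The general case follows by density.

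Thus $D(m^2)=0$ for $t\geq R$, so $D(m^2)$ has compact support. By the theorem of supports \cite[Theorem 4.3.3]{Ho}, this support lies in the convex hull of $\supp F(m^2)$, hence in $\Omega$.
\end{proof}

Let $Q_l$ be as in \eqref{Q}, with Green operators $G_l$, and let $f\in C_c^\infty(W\times\R)$. By \eqref{prod}, $G_lf$ has compact support in $\sigma$, locally uniformly in $p$. Its Fourier transform in $\sigma$ is $E_l(m^2)\widehat f(\cdot,m)$. Proposition \ref{propM} therefore gives
\begin{equation}\label{red}
G_1f=G_2f\quad\mbox{outside }\overline\Omega\times\R,\qquad f\in C_c^\infty(W\times\R).
\end{equation}
These are data for a local wave equation.

\subsection{Local inverse problem}
We treat \eqref{red} and problem (B) together. Let $N=\R^d$ with $d\geq3$. Let $Q_1,Q_2$ be wave operators for globally hyperbolic metrics $h_1,h_2$ on $N$. Suppose that the operators and the time orientations agree outside a closed set $K$. Let $\cW$ be open, with $\overline{\cW}\cap K=\emptyset$. For $p\in N$ put
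\[
\Pi_l(p)=\{y\in\cW:y\leq_lp\},\qquad S_l(p)=\{y\in\Pi_l(p):y\not\ll_lp\}.
\]
By (F1), $S_l(p)$ is the boundary of $\Pi_l(p)$ in $\cW$. We say that $p$ is \emph{lit} for $h_l$ if $S_l(p)\setminus\{p\}\neq\emptyset$. Without qualification, this word refers to $h_1$. We assume:
\begin{itemize}
\item[(H1)] $G_1f=G_2f$ in $N\setminus K$ for all $f\in C_c^\infty(\cW)$.
\item[(H2)] Every point of $K$ is lit.
\item[(H3)] If $S_l(p)\subset\Pi_{l'}(p')$ for some $l,l'\in\{1,2\}$ and $p,p'\in N$, then $\Pi_l(p)\subset\Pi_{l'}(p')$.
\end{itemize}

A \emph{matching} on an open set $U$ of lit points consists of a local diffeomorphism $\Phi:U\to N$, a smooth nowhere vanishing $\mu$ and a smooth $\lambda>0$, such that in $U$
\begin{align}
Q_1(\mu\,\Phi^*v)&=\lambda\mu\,\Phi^*(Q_2v), && v\in C^\infty(N),\label{M1}\\
G_1f&=\mu\,\Phi^*(G_2f), && f\in C_c^\infty(\cW).\label{M2}
\end{align}
By \eqref{M1}, $\Phi^*h_2=\lambda h_1$. We also require that $\Phi$ preserve the time orientation. By continuity, \eqref{M2} holds for all $f\in\mathcal E'(\cW)$. A point is \emph{matched} if there is a matching on a neighborhood of it.

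\begin{Lemma}\label{lemU}
The lit points form an open set. Every matching has injective $\Phi$ and satisfies $\Pi_2(\Phi(p))=\Pi_1(p)$. Two matchings agree wherever both are defined. If $p_1\in K$ and $\Pi_2(p_2)=\Pi_1(p_1)$, then $p_2\in K$.
\end{Lemma}

So there is a single matching on the open set $\mathcal M$ of matched points. By (H1), all lit points outside $K$ belong to $\mathcal M$, and there the matching is $(\mathrm{Id},1,1)$.

\begin{Lemma}\label{lemC}
Let $\psi$ be a temporal function for $h_1$, and let $p_1\in K$. If all points $p$ near $p_1$ with $\psi(p)>\psi(p_1)$ are matched, then $p_1$ is matched.
\end{Lemma}

We first deduce the theorems from these two lemmas.

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $Q_l$ as in \eqref{Q}, $K=\overline\Omega\times\R$ and $\cW=W\times\R$. Then $d=n+2\geq3$, and (H1) is \eqref{red}. By \eqref{prod}, the intersection of $\Pi_l(p,\sigma)$ with a line $\{y\}\times\R$ is empty or a compact interval centered at $\sigma$. Its endpoints lie in $S_l(p,\sigma)$. This gives (H3).

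For (H2) it now suffices to show that $y\leq_1p$ for $y\in W$ and $p\in\overline\Omega$. A past inextendible causal curve from $p$ leaves $\overline\Omega$ through the bottom or the side, and from the side we can descend vertically to the bottom. By \eqref{pos}, every point of the bottom is joined to $y$ by a timelike segment in $\{t\leq-R\}$.

A translate of a matching in $\sigma$ is a matching. Hence $K\setminus\mathcal M=K_0\times\R$ with $K_0$ compact. If $K_0\neq\emptyset$, let $\psi$ be a temporal function for $g_1$. It is also temporal for $h_1$, and it attains its maximum on $K_0\times\R$. This contradicts Lemma \ref{lemC}. Thus $K\subset\mathcal M$, and we extend the matching to $N$ by $(\mathrm{Id},1,1)$.

The resulting map preserves the centers of the intervals above and commutes with translations in $\sigma$. So it has the form $(p,\sigma)\mapsto(\Phi(p),\sigma)$, and likewise $\mu,\lambda$ do not depend on $\sigma$. By Lemma \ref{lemU}, $\Phi$ maps $\overline\Omega$ injectively into itself. It is a local diffeomorphism and equals the identity outside $\Omega$, so it is a diffeomorphism of $\R^{1+n}$. Finally, $\Phi^*g_2+d\sigma^2=\lambda(g_1+d\sigma^2)$ forces $\lambda=1$. Then \eqref{M1} gives \eqref{gauge}.
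\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $Q_l=P_l$, $K=\overline\Omega$ and $\cW=\R\times\{|x|>2R\}$. Each vertical line in $\cW$ meets $\Pi_l(p)$ in a half-line $\{t\leq t_0\}$ with $t_0$ finite, and the endpoint lies in $S_l(p)$. This gives (H2) and (H3).

Let $f\in C_c^\infty(\cW)$. In $\R\times B$, replace $G_1f$ by a solution of $P_2v=0$ that has the same Cauchy data and vanishes for $t\ll0$. The resulting function solves $P_2u=f$, so it is $G_2f$. Thus $D=G_1f-G_2f$ is supported in $[-R,\infty)\times\overline B$. For $t\geq R$ it is a free wave. Its first derivatives are bounded and tend to zero pointwise as $t\to\infty$, by the Riemann--Lebesgue lemma. So its conserved energy is zero, and (H1) holds.

As before, a temporal function cannot attain a maximum on the compact set $K\setminus\mathcal M$. Hence this set is empty, and we obtain $\Phi,\mu,\lambda$.

Let $P_l=\Box_{g_l}$. Taking $v=1$ gives $\Box_{g_1}\mu=0$, so $\mu\equiv1$. Then
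\[
\Box_{g_1}=\lambda\,\Box_{\lambda g_1}=\Box_{g_1}-\tfrac{n-1}{2}\nabla_{g_1}\log\lambda .
\]
Hence $\lambda\equiv1$ and $g_1=\Phi^*g_2$.
\end{proof}

The proofs of the two lemmas take four propositions, none of which uses (H1)--(H3). A future null geodesic $\gamma:[0,1]\to N$ is a \emph{regular ray} if $\gamma(-\eps)\not\ll\gamma(1)$ for some $\eps>0$. Initial pieces of a regular ray are regular. The first proposition is the familiar smoothness of the arrival time before the cut locus, cf.\ \cite{KLU}.

\begin{Proposition}\label{propR}
Let $\gamma$ be a regular ray from $y$ to $p$ in a globally hyperbolic $(N,h)$. For $(y',p')$ near $(y,p)$ there is a smooth $v(y',p')\in T_{y'}N$ with $\exp v=p'$ and $v(y,p)=\dot\gamma(0)$. With $\Gamma=h(v,v)$,
\begin{equation}\label{Gam}
y'\leq p'\iff\Gamma(y',p')\leq0 .
\end{equation}
Let $c:[-\eps,\eps]\to N$ be a future timelike arc with $c(0)=y$. Then
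\begin{equation}\label{om}
\omega(p')=\max\{\zeta:c(\zeta)\leq p'\}
\end{equation}
is smooth near $\gamma((0,1])$ and vanishes on $\gamma$. The field $-\nabla\omega$ is null, future directed, and tangent to $\gamma$.
\end{Proposition}

\begin{proof}
Apply (F2) to the backward extension of $\gamma$. It shows that $\gamma$ is the only causal curve from $y$ to $p$, and that $y$ and $p$ are not conjugate. So $v$ exists and is locally unique. By the Gauss lemma, the gradients of $\Gamma$ in $y'$ and $p'$ are $-2$ times the initial velocity and $2$ times the final velocity of the geodesic. In particular, $\Gamma$ has positive derivative when $y'$ moves in a future timelike direction.

If $\Gamma\leq0$, then $v$ is future causal and $y'\leq p'$. Conversely, suppose that $y_i\leq p_i$ and $\Gamma(y_i,p_i)>0$, with $(y_i,p_i)\to(y,p)$. Move $y_i$ along a fixed future timelike field to the last point $y_i'$ with $y_i'\leq p_i$. Since $y\not\ll p$ and $\leq$ is closed, $y_i'$ exists for large $i$ and tends to $y$. So $\Gamma(y_i',p_i)>0$.

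On the other hand $y_i'\not\ll p_i$, so $p_i=\exp v_i$ for a future null vector $v_i$ at $y_i'$. The $v_i$ are bounded, since otherwise a limit of their directions would give a future inextendible null geodesic inside a compact set. By the uniqueness of $\gamma$, $v_i\to\dot\gamma(0)$. Hence $v_i=v(y_i',p_i)$ and $\Gamma(y_i',p_i)=0$ for large $i$, a contradiction. This proves \eqref{Gam}.

By \eqref{Gam}, near $p$ the function $\omega$ is the solution of $\Gamma(c(\omega),p')=0$ given by the implicit function theorem. So $-\nabla\omega$ is a positive multiple of the final velocity. The same applies to the initial pieces of $\gamma$.
\end{proof}

\begin{Proposition}\label{propS}
Let $p_1$ be lit and $\Pi_1(p_1)=\Pi_2(p_2)$. Then there are $y^1,\dots,y^J\in\cW$ and regular $h_l$-rays $\gamma_l^j$ from $y^j$ to $p_l$, with the same initial direction for $l=1,2$, such that the following holds. If $\omega_l^j$ is defined by \eqref{om}, with the metric $h_l$ and an arc $c^j\subset\cW$ through $y^j$, then
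\begin{itemize}
\item[(i)] $(\omega_l^1,\dots,\omega_l^d)$ are coordinates near $p_l$, for $l=1,2$;
\item[(ii)] a quadratic form on $T^*_{p_1}N$ that vanishes on every $d\omega_1^j$ is a multiple of $h_1^{-1}$.
\end{itemize}
If $h_1=h_2$, then $p_1=p_2$.
\end{Proposition}

\begin{proof}
We have $S_1(p_1)=S_2(p_2)=:S$. Take $y_-\in S\setminus\{p_1\}$ and a null $h_1$-geodesic from $y_-$ to $p_1$. Let $y\neq p_1,p_2$ be a slightly later point on it, so that the segment from $y_-$ to $y$ lies in $\cW$. Then $y\in S$. Follow this segment, and then an $h_l$-causal curve from $y$ to $p_l$. By (F2) the result is an unbroken null geodesic. So for both $l$ there is a regular ray from $y$ to $p_l$.

By \eqref{Gam}, near $y$ the set $S$ is a smooth null hypersurface. For each $l$ it is the diffeomorphic image, under $\exp_{p_l}$, of an open piece of the past null cone at $p_l$. The geodesic from any $y'\in S$ near $y$ to $p_l$ is a regular ray, since a short backward extension stays in $S$. Its initial direction is the null normal of $S$, for both $l$. The corresponding $d\omega_l(p_l)$ is a nonzero multiple of the covector dual to its final velocity.

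Since $d\geq3$, an open piece of a null cone lies in no hyperplane, and a quadratic form that vanishes on it is a multiple of the metric. Choose $y^1,\dots,y^d$ in turn, each outside two closed nowhere dense subsets of $S$, so that (i) holds. Then add points until (ii) holds.

Suppose that $h_1=h_2$ and $p_1\neq p_2$. Then all these rays pass through both points, in the same order, say $p_1$ first. Follow one of them from $y'$ to $p_1$, and one with a different direction from $p_1$ to $p_2$. By (F2), $y'\ll p_2$. This contradicts $y'\in S$.
\end{proof}

Next we produce waves that jump across these fronts and vanish identically ahead of them. Let $H$ be the Heaviside function.

\begin{Proposition}\label{propW}
In the situation of Proposition \ref{propS}, for each $j$ there are sources $f_\zeta^j\in\mathcal E'(\cW)$, independent of $l$, such that for $\zeta$ near $0$ and $p$ near $p_l$
\begin{equation}\label{jump}
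G_lf^j_\zeta=H(\omega_l^j-\zeta)\,A_l^j(\cdot,\zeta).
\end{equation}
Here $A_l^j$ is smooth near $(p_l,0)$ and $A_l^j(p_l,0)\neq0$.
\end{Proposition}

\begin{proof}
We drop $j$ and put $Y_l=-\nabla\omega_l$. Choose $p_*\neq y$ on the common initial piece of the two rays, close to $y$. Near $p_*$ we have $\omega_1=\omega_2$, because there $\Gamma$ involves only geodesics in $\cW$. Flow a small transversal disc $\Theta$ centered at $p_*$ along $Y_l$. This gives a tube with coordinates $(\rho,\theta)\in(-\eps,\rho_l+2\eps)\times\Theta$, in which $Y_l=\partial_\rho$ and $p_l=(\rho_l,0)$. For small $\eps<\rho_l$, the part $\{|\rho|<\eps\}$ lies in $\cW$ and is the same for both $l$.

The commutator $\mathcal T_l=[Q_l,\omega_l]$ equals $2\partial_\rho$ plus a function. Solve
\[
\mathcal T_lv_{l,0}=0,\qquad \mathcal T_lv_{l,i+1}=-Q_lv_{l,i},
\]
with $v_{l,0}=\beta(\theta)$ and $v_{l,i+1}=0$ at $\rho=0$. Here $\beta\in C_c^\infty(\Theta)$ and $\beta(0)=1$. By Borel's lemma there is a smooth $v_l(p,r)\sim\sum_iv_{l,i}(p)r^i/i!$, supported where $\theta\in\supp\beta$. Put $w_l=H(r)v_l(p,r)$ with $r=\omega_l(p)-\zeta$. Since $d\omega_l$ is null, the transport equations imply that $Q_lw_l$ is smooth in $(p,\zeta)$.

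Take $\chi_l(\rho)\in C_c^\infty(0,\rho_l+\eps)$ equal to one on $[\eps/2,\rho_l+\eps/2]$, with $\chi_1=\chi_2$ for $\rho<\eps$. Write $[Q_l,\chi_l]w_l=f_l+f_l^+$, where $f_l$ is supported in $\{\rho\leq\eps/2\}$ and $f_l^+$ in $\{\rho\geq\rho_l+\eps/2\}$. If $\supp\beta$ is small, $f_l^+$ is supported close to a piece of the ray that comes strictly after $p_l$. Then $G_lf_l^+=0$ near $p_l$, by (F1).

For $|\rho|<\eps$ the Taylor series of $v_1$ and $v_2$ agree, so $f_l-f_1$ is smooth in $(p,\zeta)$. We take $f_\zeta=f_1$. Near $p_l$,
\[
G_lf_\zeta=w_l-G_l\big(\chi_lQ_lw_l+f_l-f_1\big).
\]
The last source is smooth in $(p,\zeta)$. It is supported where $\omega_l\geq\zeta$, hence in the causal future of $c(\zeta)$. So the last term is smooth in $(p,\zeta)$ and is supported in that future as well. By \eqref{om}, near $p_l$ it vanishes where $\omega_l\leq\zeta$. This gives \eqref{jump}, with $A_l(p_l,0)=v_{l,0}(p_l)\neq0$.
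\end{proof}

The last ingredient is the backward energy inequality, with the flux through a front retained.

\begin{Proposition}\label{propE}
Let $\cL=-k^{\alpha\beta}\partial_\alpha\partial_\beta+b^\alpha\partial_\alpha$ be a wave operator near $0\in\R^d$. Let $\psi$ and $\omega$ be smooth, vanish at $0$ and increase to the future, with $d\psi$ timelike and $d\omega$ null and nonzero. Put
\[
Yv=-k(d\omega,dv),\qquad\Lambda=\{|p|^2-\eps\leq\psi\leq0\},\qquad\Lambda_\zeta=\Lambda\cap\{\omega\geq\zeta\}.
\]
There is $C$ such that, for all small $\eps>0$, all $\zeta\in\R$ and all smooth $v$ with $v=0$ and $dv=0$ on $\Lambda_\zeta\cap\{\psi=0\}$,
\[
\frac1\eps\int_{\Lambda_\zeta}\big(|dv|^2+|v|^2\big)+\int_{\Lambda\cap\{\omega=\zeta\}}\big(|Yv|^2+|v|^2\big)\,dS\leq C\int_{\Lambda_\zeta}|\cL v|^2 .
\]
\end{Proposition}

\begin{proof}
The function $\phi=\psi-|p|^2$ is temporal near $0$ and takes values in $[-\eps,0]$ on $\Lambda$. Define a vector field $\mathcal J$ by
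\[
\langle\mathcal J,\xi\rangle=2\re\big(k(d\phi,dv)\,\overline{k(\xi,dv)}\big)-k(d\phi,\xi)\big(k(dv,d\bar v)+|v|^2\big).
\]
Computing in an orthonormal frame, we find $c>0$ with
\[
\langle\mathcal J,d\phi\rangle\geq c\big(|dv|^2+|v|^2\big),\qquad\langle\mathcal J,d\omega\rangle\geq c\big(|Yv|^2+|v|^2\big).
\]
Moreover $|\operatorname{div}\mathcal J|\leq C(|\cL v|^2+|dv|^2+|v|^2)$.

Apply the divergence theorem on $\Lambda_\zeta\cap\{\phi\geq s\}$, for $-\eps\leq s\leq0$. The face $\psi=0$ contributes nothing. On the other two faces, $d\phi$ and $d\omega$ are inward conormals, so their contributions have the same sign. With $\mathcal E(s)=\int_{\Lambda_\zeta\cap\{\phi=s\}}(|dv|^2+|v|^2)\,dS$ we get
\[
\mathcal E(s)+\int_{\Lambda\cap\{\omega=\zeta,\ \phi\geq s\}}\big(|Yv|^2+|v|^2\big)\,dS\leq C\int_{\Lambda_\zeta}|\cL v|^2+C\int_s^0\mathcal E(s')\,ds' .
\]
By Gronwall's inequality, the left side is at most $C\int_{\Lambda_\zeta}|\cL v|^2$. Taking $s=-\eps$ bounds the flux, and integrating in $s$ bounds the first term.
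\end{proof}

\begin{proof}[Proof of Lemma \ref{lemU}]
Let $p$ be lit. By Proposition \ref{propS}, with both metrics equal to $h_1$, there is a regular ray from a point of $\cW$ to $p$. For $p'$ near $p$ we then have $c(\omega(p'))\in S_1(p')\setminus\{p'\}$. So the lit points form an open set.

Consider a matching on $U$, and let $p\in U$, $y\in\cW$. By \eqref{M2}, the support of the kernel of $G_1$ contains $(p,y)$ exactly when that of $G_2$ contains $(\Phi(p),y)$. By (F2) and (F4),
\[
S_1(p)\subset\Pi_2(\Phi(p)),\qquad S_2(\Phi(p))\subset\Pi_1(p).
\]
Now (H3) gives $\Pi_2(\Phi(p))=\Pi_1(p)$. In the same way, (H1) gives $\Pi_1=\Pi_2$ on $N\setminus K$.

By Proposition \ref{propS}, $\Phi(p)$ is lit for $h_2$. The last assertion of that proposition, applied to $h_1$ and to $h_2$, shows that $\Phi$ is injective and unique. Then \eqref{M2} and Proposition \ref{propW}, with a small $\zeta<0$, determine $\mu$, and $\Phi^*h_2=\lambda h_1$ determines $\lambda$.

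Finally, let $p_1\in K$ and $\Pi_2(p_2)=\Pi_1(p_1)$. If $p_2\notin K$, then $\Pi_1(p_2)=\Pi_1(p_1)$. So $p_2=p_1\in K$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemC}]
We may assume that $\psi(p_1)=0$.

\smallskip
\emph{Step 1: the corresponding point.}
Let $\vartheta(s)$, $0\leq s\leq s_0$, be a short future timelike curve starting at $p_1$. It lies in $\mathcal M$ for $s>0$, and $\Phi\circ\vartheta$ is future timelike for $h_2$. For $y$ in the non-empty set $\Pi_1(p_1)$, Lemma \ref{lemU} gives
\[
y\leq_2\Phi(\vartheta(s))\leq_2\Phi(\vartheta(s_0)).
\]
By (F1), $\Phi(\vartheta(s))$ has a limit point $p_2$ as $s\to0$, and $\Pi_1(p_1)\subset\Pi_2(p_2)$. Also $p_2\leq_2\Phi(\vartheta(s))$, so $\Pi_2(p_2)\subset\Pi_1(\vartheta(s))$ for all $s>0$. Letting $s\to0$, we obtain $\Pi_2(p_2)=\Pi_1(p_1)$. By Lemma \ref{lemU}, $p_2\in K$.

\smallskip
\emph{Step 2: fixing the gauge.}
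Take $\omega_l^j$ and $A_l^j$ from Propositions \ref{propS} and \ref{propW}. We use the coordinates $(\omega_l^1,\dots,\omega_l^d)$ to identify neighborhoods of $p_1$ and $p_2$, both disjoint from $\overline{\cW}$, with one neighborhood $U$ of $0\in\R^d$. We choose $U$ so that $U^+=U\cap\{\psi>0\}$ is connected and consists of matched points.

If $p\in U^+$ and $\Phi(p)$ lies in the second chart, then $\omega_2^j(\Phi(p))=\omega_1^j(p)$ for all $j$, by \eqref{om} and Lemma \ref{lemU}. So $\Phi(p)=p$ in coordinates. The set of such $p$ is thus open and closed in $U^+$, and it is non-empty by Step 1. Hence in $U^+$ we have $\Phi=\mathrm{Id}$, $\omega_1^j=\omega_2^j$ for all $j$, and $h_2=\lambda h_1$. By continuity, $d\psi$ is timelike for $h_2$ near $0$. From now on we shrink $U$ when needed.

Fix a small $\zeta_0<0$ and put $u_l=G_lf^1_{\zeta_0}$. In $U$ these functions are smooth and nowhere zero, and $Q_lu_l=0$. In $U^+$ we have $u_1=\mu u_2$. Define
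\[
\cL_lv=\varrho_l\,u_l^{-1}Q_l(u_lv)=-k_l^{\alpha\beta}\partial_\alpha\partial_\beta v+b_l^\alpha\partial_\alpha v,\qquad\varrho_l=-1/h_l^{-1}(d\psi,d\psi).
\]
Then $\cL_1=\cL_2$ in $U^+$, by \eqref{M1}. In all of $U$,
\begin{equation}\label{norm}
k_l(d\psi,d\psi)=-1,\qquad k_l(d\omega_l^j,d\omega_l^j)=0,\qquad b_l^\alpha=\cL_l\,\omega_l^\alpha\quad(1\leq\alpha\leq d).
\end{equation}

\smallskip
\emph{Step 3: straightening the fronts.}
Put $Z_l^j(p,r)=A_l^j(p,\omega_l^j(p)-r)/u_l(p)$. These functions are smooth and nonzero near $(0,0)$. By \eqref{M2}, $Z_1^j=Z_2^j$ for $p\in U^+$ and small $r\geq0$.

By \eqref{jump}, $\cL_l$ annihilates $H(\omega_l^j-\zeta)Z_l^j(\cdot,\omega_l^j-\zeta)$ for every small $\zeta$. The regular part of this equation and the part carried by the front are
\begin{align}
\cL_lZ_l^j-2k_l(d\omega_l^j,d_p\partial_rZ_l^j)+(\cL_l\omega_l^j)\,\partial_rZ_l^j&=0,\qquad r\geq0,\label{bulk}\\
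-2k_l(d\omega_l^j,d_pZ_l^j)+(\cL_l\omega_l^j)\,Z_l^j&=0,\qquad r=0.\label{front}
\end{align}
Put $V^j=Z_1^j-Z_2^j$, $\eta^j=\omega_1^j-\omega_2^j$, $Y^j=-k_1(d\omega_1^j,d_p\,\cdot\,)$ and
\[
e=|k_1-k_2|+\sum_j\big(|d\eta^j|+|\cL_1\omega_1^j-\cL_2\omega_2^j|\big).
\]
By \eqref{norm}, $|b_1-b_2|\leq Ce$. So the coefficients of the two equations \eqref{bulk} differ by $O(e)$. For $v_\zeta^j(p)=V^j(p,\omega_1^j(p)-\zeta)$ this gives
\begin{equation}\label{e1}
|\cL_1v_\zeta^j|\leq Ce\quad\mbox{in }\{\omega_1^j\geq\zeta\},
\end{equation}
uniformly for small $\zeta$. Since $\cL_1\eta^j=(\cL_1\omega_1^j-\cL_2\omega_2^j)-(\cL_1-\cL_2)\omega_2^j$, we also have
\begin{equation}\label{e2}
|\cL_1\eta^j|\leq Ce .
\end{equation}

We now bound $e$. By \eqref{norm}, $(k_1-k_2)(d\psi,d\psi)=0$ and
\[
(k_1-k_2)(d\omega_1^j,d\omega_1^j)=k_2(d\omega_2^j,d\omega_2^j)-k_2(d\omega_1^j,d\omega_1^j)=O(|d\eta^j|).
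\]
By Proposition \ref{propS}(ii), a quadratic form is determined by its values on $d\psi$ and the $d\omega_1^j$. This holds at $0$, hence uniformly near $0$. So $|k_1-k_2|\leq C\sum_j|d\eta^j|$. Next we solve \eqref{front} for $\cL_l\omega_l^j$ and subtract. Altogether,
\begin{equation}\label{e3}
e\leq C\sum_j\big(|d\eta^j|+|Y^jV^j(\cdot,0)|+|V^j(\cdot,0)|\big).
\end{equation}

\smallskip
\emph{Step 4: conclusion.}
We apply Proposition \ref{propE} with $\cL_1$ and $\omega_1^j$. The constants below do not depend on $\eps$. The function $\eta^j$ vanishes in $U^+$. Taking $\zeta$ so negative that $\Lambda_\zeta=\Lambda$, we get from \eqref{e2}
\[
\int_\Lambda|d\eta^j|^2\leq C\eps\int_\Lambda e^2 .
\]
The function $V^j$ vanishes with its derivatives where $\psi\geq0$ and $r\geq0$. So the proposition also applies to $v_\zeta^j$. Since $Y^j\omega_1^j=0$, it gives with \eqref{e1}
\[
\int_{\Lambda\cap\{\omega_1^j=\zeta\}}\big(|Y^jV^j(\cdot,0)|^2+|V^j(\cdot,0)|^2\big)\,dS\leq C\int_\Lambda e^2 .
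\]
On $\Lambda$ we have $|p|\leq\sqrt\eps$, so $|\omega_1^j|\leq C\sqrt\eps$. We integrate over this range of $\zeta$, and use the coarea formula and \eqref{e3}. The result is
\[
\int_\Lambda e^2\leq C\sqrt\eps\int_\Lambda e^2 .
\]
Hence $e=0$ on $\Lambda$ for small $\eps$. So $\cL_1=\cL_2$ on $\Lambda\cup U^+$, which is a neighborhood of $0$. This is \eqref{M1}, with $\Phi=\mathrm{Id}$ in coordinates, $\mu=u_1/u_2$ and $\lambda=\varrho_2/\varrho_1$. The time orientation is preserved in $U^+$, and so near $0$.

For $f\in C_c^\infty(\cW)$, the function $G_1f/u_1-G_2f/u_2$ vanishes in $U^+$ and is annihilated by $\cL_1$ on $\Lambda$. By Proposition \ref{propE} it vanishes on $\Lambda$. This is \eqref{M2}, and $p_1$ is matched.
\end{proof}

The proofs of Theorems \ref{thm1} and \ref{thm2} are now complete.

\section{Gauge invariance and the exceptional exponent}\label{sec4}

Suppose that $P_1$ and $P_2$ are related by \eqref{gauge}, with $\Phi=\mathrm{Id}$ and $\mu=1$ outside $\Omega$. For $f\in C_c^\infty(W)$, the function $\mu\,\Phi^*E_2(z)f$ solves $(P_1+z)u=f$ and vanishes for $t\ll0$. So it equals $E_1(z)f$. By \eqref{frac}, $P_1^{-a}f=P_2^{-a}f$ outside $\Omega$.

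Next, \eqref{rot} was derived for any two admissible operators, without using \eqref{hyp}. Its right side vanishes if $n$ is even and $a=\frac12$. Similarly, if $n\geq3$ is odd, $D(0)$ vanishes in $\widetilde W$ by the strong Huygens principle. We have proved the following.

\begin{Theorem}
Let $P_1,P_2$ be admissible, and let $W,\widetilde W$ be as in \eqref{pos}. Then $\mathcal C^{(1)}_{(W,\widetilde W)}=\mathcal C^{(2)}_{(W,\widetilde W)}$ in each of these cases:
\begin{itemize}
\item[(i)] $P_1$ and $P_2$ are related as in the conclusion of Theorem \ref{thm1};
\item[(ii)] $n$ is even and $a=\frac12$;
\item[(iii)] $n\geq3$ is odd and $a=1$, where $P^{-1}=E(0)$.
\end{itemize}
\end{Theorem}

Thus, for $0<a<1$, the data carry no information about $P$ in case (ii), and in every other case they determine $P$ exactly up to the gauge \eqref{gauge}.

\end{document}
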